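\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\setlist{leftmargin=2.6em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tot}{\mathbf{t}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Pin}{\mathrm{Pi}_n}

\title[The Sperner property of integer partitions]{The refinement order on partitions of a large integer is Sperner}
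\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 06A07, 05A17; Secondary 05D05, 11P82, 60C05}
\keywords{integer partitions, refinement, Sperner property, Hall's theorem, unimodality}

\begin{document}

\begin{abstract}
Order the partitions of $n$ by refinement. The levels of this poset have sizes $p(n,k)$, which are unimodal in $k$ by theorems of
Szekeres and Padhi. It has been an open question whether the largest level is a largest antichain. We prove that it is, for all
sufficiently large $n$. More precisely, the smaller of any two consecutive levels can be matched into the larger by merging two
parts or splitting one. We first show that a set violating Hall's condition must lie near the largest level and must follow the
limit shape of a random partition. We then rule out such sets by an inequality whose error is smaller than any prescribed power
of $n$. The threshold for $n$ is not computed.
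\end{abstract}

\maketitle

%======================================================================
\section{Introduction}
%======================================================================

Let $P(n,k)$ be the set of partitions of $n$ with exactly $k$ parts, and let $p(n,k)$ be its size. Join $\lambda\in P(n,k+1)$ to
$\mu\in P(n,k)$ if $\mu$ arises from $\lambda$ by \emph{merging} two parts, that is, by replacing them with their sum. These edges
are the cover relations of the refinement order $\Pin$. A graded poset is \emph{Sperner} if none of its antichains is larger than
its largest level.

\begin{maintheorem}
There is $n_0$ such that, for all $n\ge n_0$ and $1\le k<n$, the graph between $P(n,k)$ and $P(n,k+1)$ has a matching that covers
the smaller of the two sets. Consequently $\Pin$ can be partitioned into $\max_kp(n,k)$ saturated chains, and $\Pin$ is Sperner.
\end{maintheorem}

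\noindent Thus each inequality between $p(n,k)$ and $p(n,k+1)$ is realised by an injection along cover relations. We do not compute
$n_0$, so the question remains open for finitely many $n$. We also do not prove the stronger normalized matching (LYM) property.

\subsection*{History}
Auluck, Chowla and Gupta~\cite{ACG} conjectured that $p(n,k)$ is unimodal in $k$. Szekeres~\cite{Sz} proved this for large $n$, and
Padhi~\cite{Padhi} has recently proved it for every $n$. Unimodality is the numerical part of the classical route to the Sperner
property; the other part is a matching between each pair of consecutive levels (see~\cite{Engel}). For partitions of a \emph{set}
that second part fails: Canfield~\cite{Can78} answered Rota's question by showing that large partition lattices are not Sperner.

The poset $\Pin$ was studied by Ziegler~\cite{Zie}, and its Sperner property is the subject of Canfield's paper~\cite{Can03}, the
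closest earlier work. Canfield checks the property by computer for small $n$, obtains matchings when the number of parts exceeds
about $n/2$, and bounds the largest antichain by a constant multiple of the largest level. That level has only about
$\sqrt n\log n$ parts, up to a constant factor. We know of no earlier proof of the Sperner property for infinitely many $n$.

\subsection*{Why an approximate flow is not enough}
At the mode, $p(n,k+1)/p(n,k)=1+O(1/n)$, and we have no lower bound for the distance of this ratio from $1$. There is therefore no
slack to absorb an error. Moreover Hall's condition concerns every set, including exponentially small ones such as the partitions
with only even parts. All our errors must be measured against the size of the set being tested, and finally against its boundary.

\subsection*{Strategy}
Put
\[
  \beta:=\frac{\sqrt{6n}}{\pi},\qquad \theta:=\frac1\beta,\qquad \Lambda:=\log\beta .
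\]
If the matching does not exist, Hall's condition fails in both directions, for a set $A\subset P(n,k+1)$ and a set $B\subset P(n,k)$.
\begin{itemize}
\item We test $A$ and $B$ against explicit weightings of the edges. This forces $k\sim\beta\Lambda$ and shows that, apart from one
  harmless exception, their elements have the usual limit shape (Theorem~\ref{thm:A}).
\item For such partitions we separate the small parts and a random pool of large parts from the rest. A small part can be removed
  and added to the pool in a way that almost preserves the uniform measure. This compares the two levels when the rest is fixed.
\item The ratio of the two levels depends on the rest. We show that this dependence works in our favour, because large parts can
  be assembled from smaller ones at a cost strictly below the gain from removing the smaller ones. The outcome is a Hall
  inequality with a boundary term (Theorem~\ref{thm:B}).
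\item So $A$ and $B$ both have extremely small boundary. This contradicts an expansion theorem of Morris and Sinclair~\cite{MS}.
\end{itemize}

Several devices are borrowed. Couplings of consecutive levels are the normalized flows of Harper~\cite{Harper}. The count of covers
in Lemma~\ref{lem:gain} is the defining property of a differential poset~\cite{Stanley}. The limit shape is the one
in~\cite{Vershik}. Identity~\eqref{eq:remove} is a telescoping form of the ratio of two Gaussian binomial coefficients, and
Lemma~\ref{lem:deposit} modifies P\'olya's urn. Adding blocks of equal parts follows Nijenhuis and Wilf~\cite{NW}, and the resulting
operator is used as in Stein's method~\cite{Stein}.

\subsection*{Organisation}
Section~\ref{sec:red} reduces the theorem to a statement about two sets. Section~\ref{sec:mult} bounds their multiplicities, and
Section~\ref{sec:shape} proves Theorem~A. Section~\ref{sec:main} states Theorem~B and sets up its main term.
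Section~\ref{sec:ingr} contains the ingredient bounds and Section~\ref{sec:B} the proof of Theorem~B. Section~\ref{sec:assembly}
assembles the Main Theorem.

\subsection*{Conventions}
We write $\zeta_2=\pi^2/6$, so $n=\zeta_2\beta^2$. Partitions are multisets, $m_i$ is the multiplicity of $i$, and $i^r$ denotes $r$
copies of $i$. For the parts exceeding $h$, we write $\ell_{>h}$ for their number, $n_{>h}$ for their sum and $d_{>h}$ for the
number of their distinct sizes. Similar subscripts have the obvious meaning, and $d=d_{>0}\le\sqrt{2n}$.

We fix small numbers $\delta,\eta,\epsilon>0$, in this order and each small in terms of the earlier ones, and put
$L:=\lfloor\beta^\epsilon\rfloor$. The number of parts of size at most $L$ is denoted by $b$. The positive constants $c,C$ and all
implied constants are absolute, while $o(1)$ terms may depend on the fixed parameters. In particular $L^C\le\beta^{0.01}$ for each
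$C$ that occurs. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $n^{-\omega(1)}$.

%======================================================================
\section{Notation and an exact reduction}\label{sec:red}
%======================================================================

Suppose that the matching in the Main Theorem fails to exist for infinitely many $n$. Fix a sequence of such pairs $(n,k)$; all
limits are taken along it. Put $X=P(n,k)$ and $Y=P(n,k+1)$. A function on partitions is \emph{$\Delta$-Lipschitz} if it changes by at
most $\Delta$ along each edge.

\subsection{Tight sets}
For a nonempty subset $S$ of $X$ or of $Y$, let $\Gamma(S)$ be its set of neighbours and $\rho(S)=|\Gamma(S)|/|S|$ its \emph{ratio}.
Call $S$ \emph{tight} if every nonempty proper subset has a larger ratio. Every nonempty set contains a tight set whose ratio is no
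larger. If $S$ is tight, there is a random edge $(\xi,\xi')$ with $\xi$ uniform on $S$ and $\xi'$ uniform on $\Gamma(S)$. To see this,
apply Hall's theorem to $|\Gamma(S)|$ copies of $S$ and $|S|$ copies of $\Gamma(S)$.

\begin{lemma}\label{lem:AB}
There are tight sets $A\subset Y$ and $B\subset X$ with ratios less than $1$ and $A\cap\Gamma(B)=\emptyset$.
\end{lemma}

\begin{proof}
K\H{o}nig's theorem gives an independent set $A_0\cup B_0$ of size greater than $\max(|X|,|Y|)$, with $A_0\subset Y$ and
$B_0\subset X$. Then $|\Gamma(A_0)|\le|X|-|B_0|<|A_0|$, and likewise for $B_0$. Pass to tight subsets.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $S$ be tight, $\Psi$ a $\Delta$-Lipschitz function, $\cU$ a set of partitions and $\alpha>0$. Suppose every nonempty subset of
$S\cap\cU\cap\{\Psi\ge s\}$ has ratio at least $e^\alpha\rho(S)$. Then for all integers $t\ge0$,
\[
  \Prob\bigl(\Psi(\xi)\ge s+2t\Delta\bigr)\le e^{-\alpha t}+t\,\Prob(\xi\notin\cU).
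\]
\end{lemma}

\begin{proof}
For $u\ge s$ let $S_u=S\cap\cU\cap\{\Psi\ge u\}$. Then
$e^\alpha\Prob(\xi\in S_u)\le\Prob(\xi'\in\Gamma(S_u))\le\Prob(\Psi(\xi)\ge u-2\Delta)$. Iterate.
\end{proof}

\subsection{Transports}
A \emph{transport} is a family of moves $\tau\to\tau'$ with weights $w\ge0$, where $\tau$ is a multiset and $\tau'$ arises from it by
one merge. For a partition $\lambda$ put
\[
  \out(\lambda)=\sum w\,\one[\tau\subset\lambda],\qquad \inn(\lambda)=\sum w\,\one[\tau'\subset\lambda],\qquad \dv=\out-\inn .
\]

\begin{lemma}\label{lem:flux}
Let $S$ be tight and $\rho'=\max(1,\rho(S))$. Let $\mu$ be the end of $(\xi,\xi')$ that lies in $X$. With the sign $+$ if $S\subset Y$
and $-$ if $S\subset X$,
\[
  \pm\E\dv(\mu)\le(\rho'-1)\,\E\out(\xi')+\E|\out(\xi')-\out(\xi)|.
\]
\end{lemma}

\begin{proof}
Replacing $\tau$ by $\tau'$ is a bijection, along edges, from $\{\lambda\in Y:\tau\subset\lambda\}$ to $\{\mu\in X:\tau'\subset\mu\}$.
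Hence $\E\out(\xi)\le\rho'\E\inn(\xi')$ if $S\subset Y$, and $\E\inn(\xi)\le\rho'\E\out(\xi')$ if $S\subset X$. Substitute
$\inn=\out-\dv$.
\end{proof}

For an integer $H\ge1$ let $T_H$ consist of the following moves, each of weight $1$, where $(i,j)$ is an ordered pair:
\[
  i^pj^q(i+j)^r\to i^{p-1}j^{q-1}(i+j)^{r+1}\qquad(i\ne j,\ \ i,j\ge H,\ \ p,q\ge1,\ \ r\ge0).
\]
Here $\out=\sum m_im_j(m_{i+j}+1)$ and $\inn=\sum(m_i+1)(m_j+1)m_{i+j}$. Cancelling terms gives
\[
  \dv=Q_H-\sum_{i\ge H}m_i^2+2\sum_{i\ge H}m_im_{2i}-\sum_{i\ne j;\ i,j\ge H}m_{i+j},\qquad
  Q_H:=\sum_{\substack{i,l\ge H\\|i-l|<H}}m_im_l .
\]
Write $\hat m_H=1+\max_{j\ge H}m_j$. Then
\begin{equation}\label{eq:TH}
  \dv\ge Q_H-n-\ell_{\ge H}\hat m_H,\qquad -\dv\ge\sum_l(l-2H)_+m_l-3\ell_{\ge H}^2 .
\end{equation}
Also $\out\le\ell_{\ge H}^2\hat m_H$, and $\out$ changes by $O((\ell_{\ge H}+1)\hat m_H)$ along an edge. These two bounds hold for every
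subfamily of $T_H$ as well.

%======================================================================
\section{Uniform bounds for multiplicities}\label{sec:mult}
%======================================================================

\begin{lemma}\label{lem:gain}
Let $S\subset Y$ be nonempty, with $m_j\ge2$ on $S$ and $S\ne\{j^{k+1}\}$. Then $\rho(S)\ge1+\frac16\sqrt{j/n}$.
\end{lemma}

\begin{proof}
First let $T$ be a set of Young diagrams with $m\ge1$ boxes, and let $U$ be the set of diagrams obtained from them by adding a box.
Adding the box to the first row is injective; let $U'$ be the part of $U$ that this map misses. If $\nu\in T$ has $\nu_1=\nu_2$,
then adding a new row to $\nu$ gives an element of $U'$. So at most $|U'|$ diagrams in $T$ have $\nu_1=\nu_2$, and only for these
does lengthening the first row increase $d$, by one. A diagram has $d+1$ upper and $d$ lower covers, so
\[
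  \sum_T(d+1)\le\sum_Ud\le\sum_Td+|U'|+|U'|\sqrt{2m+2}.
\]
Hence $|U|\ge\bigl(1+(1+\sqrt{2m+2})^{-1}\bigr)|T|$.

Now split $S$ into classes according to the multiset $\lambda'$ of parts not divisible by $j$. Encode the remaining parts $tj$ by a
diagram with rows $t-1$. Its size $m<n/j$ is determined by $\lambda'$, and adding a box means merging $j$ with a multiple of $j$.
If $m\ge1$, the class has at least $1+\frac13\sqrt{j/n}$ times as many neighbours with the same $\lambda'$. If $m=0$, the class is a
single partition and has one such neighbour. Unless $\lambda'=\emptyset$, it has a second, obtained by adding $j$ to the largest
part of $\lambda'$. These second neighbours are distinct and have empty diagram, so nothing is counted twice. The single
exceptional partition costs at most a factor $2$ in the gain.
\end{proof}

Put $c_0=1/20$.

\begin{lemma}\label{lem:mult}
Let $S\subset Y$ be tight with $\rho(S)\le1+c_0\theta$, and suppose that $S$ is not a single partition with all parts equal. Then
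\begin{equation}\label{eq:tail}
  \Prob(m_j(\xi)\ge t)\le Ce^{-ct\sqrt{j/n}},
\end{equation}
and for $h\ge2$,
\begin{equation}\label{eq:mean}
  \E\,\ell_{\le h}(\xi)\le C\beta(\log h+\Lambda^{3/4}).
\end{equation}
Moreover $k=O(\beta\Lambda)$.
\end{lemma}

\begin{proof}
For \eqref{eq:tail}, use Lemmas~\ref{lem:decay} and~\ref{lem:gain} with $\Psi=m_j$, $\Delta=2$ and $\alpha=\frac1{20}\sqrt{j/n}$. The
iteration needs a separate argument only if $S_u=\{j^{k+1}\}$. In that case $\rho(S)<1$ by tightness, so
$|S_{u-4}|\ge1/\rho(S)>1$, and the size at least doubles.

By \eqref{eq:tail}, $\E\hat m_H\le C\beta H^{-1/3}$ for $H\le n$. Let $N_H$ count the parts in $[H,2H)$, so that $N_H^2\le Q_H$.
Lemma~\ref{lem:flux} and \eqref{eq:TH} give
\[
  \E N_H^2\le n+Ck\bigl(1+(\rho'-1)k\bigr)\beta H^{-1/3}.
\]
Take $S=A$, so that $\rho'=1$, and sum $\E N_H$ over powers of two. This gives $k\le C\beta\Lambda+C\sqrt{k\beta}$, whence
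$k=O(\beta\Lambda)$. For general $S$ we now have $\E N_H\le C\beta(1+\Lambda H^{-1/6})$, while \eqref{eq:tail} gives
$\E N_H\le C\beta\sqrt H$. Use the second bound for $H\le\Lambda^{3/2}$ and the first for larger $H$ to obtain \eqref{eq:mean}.
\end{proof}

\begin{corollary}\label{cor:many}
There is an absolute constant $C_1\ge1$ such that every nonempty subset of $Y\cap\{b\ge C_1\beta\log L\}$ has ratio at least
$1+c_0\theta$.
\end{corollary}

\begin{proof}
Otherwise some tight subset contradicts \eqref{eq:mean} with $h=L$. A partition with all parts equal has $b=0$, since $n/(k+1)>L$.
\end{proof}

%======================================================================
\section{The tails and the shape of tight sets}\label{sec:shape}
%======================================================================

Call a partition of $n$ \emph{regular} if it satisfies the following conditions.
\begin{enumerate}[label=(R\arabic*)]
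\item For all $u\ge\eta$, \ $|\theta d_{>u\beta}-e^{-u}|\le\eta$ and $|\theta\ell_{>u\beta}+\log(1-e^{-u})|\le\eta$.
\item At least $0.96\beta\Lambda$ parts lie in $(L,\beta^{0.97}]$, and $0.7\le b\theta/\log L\le3C_1$.
\item For some power of two $H$ with $(H,2H]\subset(\beta^{0.98},\beta^{0.99}]$, at least $0.95H$ sizes in $(H,2H]$ have multiplicity
  at least $\beta^{0.005}$.
\end{enumerate}

\begin{theorem}[Theorem A]\label{thm:A}
We have $k=(1+o(1))\beta\Lambda$. If $\xi$ is uniform on $B$, then w.o.p.\ every partition within distance $5$ of $\xi$ is regular.
If $\xi$ is uniform on $A$, then w.o.p.\ either the same holds or $b(\xi)>2.9\,C_1\beta\log L$.
\end{theorem}

We shall obtain (R1)--(R3) for $\xi$ with room to spare, which covers the nearby partitions. For $I=(\beta^a,\beta^{a'}]$ with fixed
$0<a<a'\le1$, put $\Lambda_I=\sum_{j\in I}1/j$ and $\beta_I=\Lambda_I^{-1}\sum_{j\in I}m_j$. Let $G=\lceil\beta\Lambda^{12}\rceil$.

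\subsection{Concentration}
For $S=A$ take the sign $+$ and $\cU=\{m_j\le\Lambda^2\sqrt{n/j}\text{ for all }j\}$. By \eqref{eq:tail}, $\xi\in\cU$ w.o.p. For $S=B$
take the sign $-$ and let $\cU$ contain all partitions.

\begin{lemma}\label{lem:conc}
Suppose that on $\cU$ and its neighbours a transport has the following properties: $\out\le n\beta\Lambda^{-30}$; $\out$ is
$n\Lambda^{-10}$-Lipschitz; and $\pm\dv\ge D-o(n)$ for a $\beta\Lambda^{15}$-Lipschitz function $D$. Then $D(\xi)\le o(n)$ w.o.p. The
bounds are uniform, so the lemma applies to polynomially many transports at once.
\end{lemma}

\begin{proof}
Let $s=o(n)$ exceed the error term in the hypothesis by $n/\Lambda$, and let $\alpha=\theta\Lambda^{20}$. By Lemma~\ref{lem:flux}, no
tight subset of $S\cap\cU\cap\{D\ge s\}$ has ratio at most $e^\alpha$. Apply Lemma~\ref{lem:decay} with
$t=\lfloor\beta\Lambda^{-16}\rfloor$.
\end{proof}

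\subsection{Lower bounds from $B$}
Since $\ell_{\ge G}\le n/G$, Lemma~\ref{lem:conc} applies to $T_G$. By \eqref{eq:TH}, w.o.p.
\begin{equation}\label{eq:nohuge}
  \sum_h\min(h,2G)\,m_h=n-o(n).
\end{equation}
Fix $I$ with $a'<1$ and a constant multiple $\tilde\beta$ of $\beta$. For $r\ge1$ let $\Psi_r:[0,\infty)\to[0,2G]$ be nondecreasing
with slope at most $1$ and $\Psi_r(0)=0$. Put $g_r(h)=\int_0^\infty\Psi_r(h+\tilde\beta v/r)e^{-v}\,dv$. Then
\[
  g_r-\frac{\tilde\beta}rg_r'=\Psi_r,\qquad 0\le g_r'\le1,\qquad |g_r''|\le\frac r{\tilde\beta},\qquad g_r(0)\le\frac{\tilde\beta}r .
\]
We move $r$ copies of $h$ to $h+j$, one at a time. For $j\in I$, $h\ne j$, $1\le s\le r$ and $u\ge0$, give weight
$g_r(h)/(j\Lambda_I)$ to
\[
  h^s(h+j)^{r-s}j^{s+ru}\ \to\ h^{s-1}(h+j)^{r-s+1}j^{s-1+ru}.
\]
A partition contains the left side only if $s\le m_h$ and $r-s\le m_{h+j}$, and then for at most $m_j/r+\one[s\le m_j]$ values of
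$u$. Hence $\out=O(Gk^2\Lambda\beta^{-a})$. Changing $m_h$ affects one value of $s$, changing $m_{h+j}$ one value of $r-s$, and
changing $m_j$ one pair $(s,u)$ for each $r$. So $\out$ is $O(Gk\Lambda\beta^{-a})$-Lipschitz. The sum over $s$ telescopes:
\[
  -\dv=\sum_{j\in I}\sum_r\sum_{h\ne j}\frac{g_r(h)}{j\Lambda_I}
  \Bigl\{\bigl(\lfloor m_j/r\rfloor+1\bigr)\one[m_{h+j}\ge r]-\lfloor m_j/r\rfloor\one[m_h\ge r]\Bigr\}.
\]
Shift $h$ in the first term. For $h>j$ use $g_r(h)-g_r(h-j)=jg_r'(h)+O(j^2r/\tilde\beta)$, and for $h\le j$ use
$g_r(h)\le g_r(0)+jg_r'(h)+O(j^2r/\tilde\beta)$. Since $\sum_{r,h}\one[m_h\ge r]\le k+1$ and $j\le\beta^{a'}$, we get $-\dv\ge D-o(n)$
with
\[
  D=\sum_{r,h}\one[m_h\ge r]\Bigl(g_r(h)-\frac{\beta_I}rg_r'(h)\Bigr)-\sum_r\frac{\beta_I}rg_r(0).
\]
This function is $O(G)$-Lipschitz. By Lemma~\ref{lem:conc}, w.o.p.
\begin{equation}\label{eq:Bineq}
  \beta_I\le\tilde\beta\quad\Longrightarrow\quad
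  \sum_{r,h}\Psi_r(h)\one[m_h\ge r]\le\sum_r\int_0^\infty\Psi_r(h)e^{-rh/\tilde\beta}\,dh+o(n).
\end{equation}
For $\Psi_r=\min(h,2G)$, the left side is $n-o(n)$ and the right side is at most $\zeta_2\tilde\beta^2+o(n)$. Therefore
\begin{equation}\label{eq:lower}
  \beta_I\ge(1-o(1))\beta\qquad\text{w.o.p.\ on }B .
\end{equation}
Letting $a\to0$ and $a'\to1$ gives $k\ge(1-o(1))\beta\Lambda$.

\subsection{Upper bounds from $A$}
Lemma~\ref{lem:conc} applies to $T_H$ for all $H\ge\beta^a/\Lambda$. So w.o.p.\ $Q_H\le n+o(n)$ for all these $H$. Extend $Q_H$ to
real $H$ by the same formula, and let $K(u)=\max(0,-\log(e^u-1))$. Then
\[
  \int_{\beta^a/\Lambda}^{\beta^{a'}}Q_H\,\frac{dH}H\ \ge\ \sum_{i,l\in I}m_im_l\,K\bigl(|\log i-\log l|+1/\Lambda\bigr).
\]
The function $K$ is convex and nonincreasing, it vanishes beyond $\log2$, and $2\int_0^\infty K=\zeta_2$. Hence
$K(|u|+1/\Lambda)$ is a positive mixture of the functions $(t-|u|)_+$ with $t\le1$. For one such function the double sum equals
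$\int(\text{number of parts in }I\cap[e^v,e^{v+t}])^2dv$. By Cauchy--Schwarz this is at least
$t^2(\Lambda_I\beta_I)^2/(\Lambda_I+2)$. Since $t^2=\int(t-|u|)_+du$, we obtain
\begin{equation}\label{eq:avgQ}
  \frac1{\Lambda_I}\int_{\beta^a/\Lambda}^{\beta^{a'}}Q_H\,\frac{dH}H\ge(\zeta_2-o(1))\beta_I^2,
  \qquad\text{so}\qquad\beta_I\le(1+o(1))\beta\quad\text{w.o.p.\ on }A .
\end{equation}
Combine this, for $a'=1$, with \eqref{eq:mean} and $\ell_{>\beta}\le\zeta_2\beta$. We get $k\le(1+Ca+o(1))\beta\Lambda$ for every
$a>0$. This proves $k=(1+o(1))\beta\Lambda$.

As the total number of parts is now known, bounds on complementary ranges give the reverse inequalities. On $B$, w.o.p.\
$\beta_I=(1+o(1))\beta$ and $b=(1+o(1))\beta\log L$. On $A$, w.o.p.\ $b\ge(1-o(1))\beta\log L$. For the rest of this section we
restrict $A$ to the event $b\le2.9\,C_1\beta\log L$. There, w.o.p., each $I\subset(L,\beta]$ contains at least
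$(a'-a-O(\epsilon))\beta\Lambda$ parts. This gives (R2) in both cases.

\subsection{The limit shape}
On $B$ we may now take $\tilde\beta=\beta$ in the conclusion of \eqref{eq:Bineq}. Let $\Psi_r=\min(h,u\beta)$, either for all $r$ or
for $r=1$ alone, the others being zero. Apply \eqref{eq:Bineq} both to $\Psi_r$ and to $\min(h,2G)-\Psi_r$. By \eqref{eq:nohuge},
equality holds up to $o(n)$ in both. This determines $\int_0^{u\beta}\ell_{>h}\,dh$ and $\int_0^{u\beta}d_{>h}\,dh$ up to $o(n)$.
The integrands are monotone, so (R1) follows.

On $A$, apply \eqref{eq:avgQ} with $I=(\beta^{1/4},\beta^{1/2}]$. It gives $H\in[\beta^{1/5},\beta^{1/2}+1]$ with
$Q_H\ge(1-O(\epsilon))n$. Suppose a subfamily of $T_H$ has $\dv=D'+o(n)$, where $D'$ is $O(G)$-Lipschitz. Lemma~\ref{lem:conc},
applied to the subfamily and to its complement, gives $D'\le o(n)$ and $Q_H-n-D'\le o(n)$. So $D'=O(\epsilon n)$. Since
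$Hk=o(n)$, the restrictions $i,j\ge H$ and $i\ne j$ can be ignored in what follows.

For $h\le G$, take the subfamily $p=q=1$, $i+j>h$. Its $\inn$ is $n_{>h}=n-n_{\le h}$, up to $o(n)$, and so
\begin{equation}\label{eq:H3}
  n_{>h}\le d\,\ell_{>h}+2d\,d_{>h/2}+O(\epsilon n).
\end{equation}
In particular $n_{>G}=O(\epsilon n)$. Next take $p=1$, $r=0$, $j>h$ and $i+j\le G$, first with $q=1$ and then with all $q$. Dropping
the condition $i+j\le G$ afterwards costs $O(\epsilon n)$. Hence, for all $h\ge0$,
\begin{equation}\label{eq:H12}
  d\,d_{>h}=\sum_{j>h}d_{>j}+O(\epsilon n),\qquad \sum_{j>h}\bigl(m_jd_{\le j}-d_{>j}\bigr)=O(\epsilon n).
\end{equation}
Finally, $N_{H'}^2\le Q_{H'}\le2n$ for all $H'\ge\beta^{1/2}$, so
\begin{equation}\label{eq:H4}
  n_{\le h}\le C\beta h+o(n).
\end{equation}

For $2d\le h\le G$ we have $d\,\ell_{>h}\le n_{>h}/2$, so \eqref{eq:H3} gives $n_{>h}\le4d\,d_{>h/2}+O(\epsilon n)$. At $h=2d$,
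together with \eqref{eq:H4}, this shows $d\ge c\beta$. For $S(h)=\sum_{j>h}d_{>j}$, the first relation in \eqref{eq:H12} reads
$d\,(S(h-1)-S(h))=S(h)+O(\epsilon n)$, with $S(0)=d^2+O(\epsilon n)$. Solving this recurrence gives
\[
  d_{>h}=de^{-h/d}+O(\epsilon\beta).
\]
Sum the second relation by parts against the monotone weight $1/d_{\le j}$. For fixed $u>0$ this gives
$\ell_{>u\beta}=-d\log(1-e^{-u\beta/d})$, with an error that is an arbitrarily small multiple of $\beta$ when $\epsilon$ is small.
By \eqref{eq:H3} and \eqref{eq:H4}, the parts outside $[u\beta,\beta/u]$ have sum $O((u+\epsilon)n)$. So $\zeta_2d^2/n\to1$ as
$\epsilon\to0$. Thus $d/\beta\to1$, and (R1) follows.

\subsection{Sizes of large multiplicity}
Let $I=(\beta^{0.98},\beta^{0.99}]$, $t_j=\lceil\beta/(j\Lambda)\rceil$ and $g(h)=\min(h,\beta)$. Put
\[
  \varphi=\sum_{j\in I}\frac{\min(m_j/t_j,1)}{j\Lambda_I},\qquad S_g=\sum_{h:\,m_h>0}g(h).
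\]
For $j\in I$ and $h\ne j$, give weight $g(h)/(j\Lambda_I)$ to the move $h\,j^t\to(h+j)\,j^{t-1}$. For $A$ use the moves with $t>t_j$,
and for $B$ those with $1\le t\le t_j$. Since $\sum_It_j=O(\beta)$, shifting $h$ as before gives, respectively,
\[
  \dv\ge\beta_I\,d_{\le\beta}-\varphi S_g-o(n),\qquad -\dv\ge(1-\varphi)S_g-o(n).
\]
The main terms are $O(\beta)$-Lipschitz, $\out=O(\beta^{2.03})$, and $\out$ is $O(\beta^{1.03})$-Lipschitz. So Lemma~\ref{lem:conc}
applies. By the limit shape, $\beta_Id_{\le\beta}$ and $S_g$ are both arbitrarily close to $(1-1/e)\beta^2$ in ratio. Hence
$\varphi\ge0.999$ w.o.p. Some dyadic interval $(H,2H]\subset I$ therefore has fewer than $0.01H$ sizes with $m_j<t_j/2$. This proves
(R3), and with it Theorem~\ref{thm:A}. \qed

%======================================================================
\section{The main term and the inequality in the window}\label{sec:main}
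%======================================================================

\subsection{Statement of Theorem B}
A \emph{monotone pair} consists of functions $f$ on $Y$ and $f^*$ on $X$, both nonnegative or both nonpositive, such that
$f(\lambda)\le f^*(\mu)$ on every edge. Let $\|f\|=\sum|f|+\sum|f^*|$, and let $\|f\|_{\rm irr}$ be the same sum over the partitions
that are not regular. An edge is \emph{light} if it merges a part $j\le i_1:=\beta\Lambda^{-1/2}$ with a part $h>L$. Let
$\partial(f)$ be the sum of $f^*(\mu)-f(\lambda)$ over the light edges with $\lambda$ regular.

\begin{theorem}[Theorem B]\label{thm:B}
Fix $M$. For large $n$ there is a number $\rho_0$ such that
\[
  \sum_Xf^*-\rho_0\sum_Yf\ \ge\ n^{-C}\partial(f)+c\,\theta\!\!\sum_{\substack{\lambda\text{ regular}\\b(\lambda)\ge1.5\beta\log L}}\!\!|f(\lambda)|
  \ -\ n^{-M}\|f\|-n^C\|f\|_{\rm irr}.
\]
This holds for all nonnegative monotone pairs if $\rho_0\ge1-\theta/4$, and for all nonpositive monotone pairs if
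$\rho_0\le1+\theta/4$. The constants $c$ and $C$ do not depend on $M$.
\end{theorem}

We shall not need to identify $\rho_0$. Until the end of Section~\ref{sec:B}, a quantity is \emph{negligible} if it is at most
$n^C(n^{-M}\|f\|+\|f\|_{\rm irr})$ in absolute value. As $M$ is arbitrary, it suffices to prove the theorem up to a negligible error.

\subsection{Lifts and states}
Let $w_s=\sum_{t\le s}(-\frac12)^t/t!\in[\frac12,1]$, the coefficient of $z^s$ in $e^{-z/2}/(1-z)$. Put $e_1=\frac12$, $e_r=1$ for
$r\ge2$, and $y(s)=(s+1)w_{s+1}/w_s$. Then $y(s)\ge\max(s,\frac12)$, $y(s)=s+O(1)$, and
\begin{equation}\label{eq:w}
  \sum_{t\le m}\frac{2^{-t}}{t!}\,w_{m-t}=1,\qquad s\,w_s=\sum_{1\le r\le s}e_rw_{s-r}.
\end{equation}
A \emph{lift} of a partition divides it into three pieces. The \emph{core} $\cc$ consists of all parts at most $L$. The \emph{pool}
is an ordered sequence of $\kappa$ of the larger parts. The remaining parts form a multiset $\sigma$, with multiplicities $s_i$, sum
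$|\sigma|$ and $\ell(\sigma)$ parts. The lift has weight $2^{-\kappa}w(\sigma)/\kappa!$, where $w(\sigma)=\prod w_{s_i}$. By
\eqref{eq:w} the lifts of a partition have total weight $1$, so we may speak of a random lift.

The \emph{state} of a lift is $\phi=(\sigma,\kappa)$, and its \emph{totals} are $\tot=(N,\kappa,b)$, where
\[
  N=n-|\sigma|-L\kappa,\qquad b=k+1-\ell(\sigma)-\kappa .
\]
The core has $b$ parts for a lift from $Y$, and $b-1$ parts for a lift from $X$. Subtracting $L$ from each pool part shows that a
core with sum $a$ admits $V(a)=\binom{N-a-1}{\kappa-1}$ pools. Put
\[
  W(N,\kappa,b)=\frac{2^{-\kappa}}{\kappa!}\sum_{\cc\text{ with }b\text{ parts}}V(|\cc|),\qquad
  P(\phi)=w(\sigma)W(\tot),\qquad R=\frac{W(N,\kappa,b-1)}{W(N,\kappa,b)} .
\]
Let $F(\phi)$ and $F^*(\phi)$ be the averages of $f$ and $f^*$ over the lifts with state $\phi$. The state $\phi$ contributes $PF$
to $\sum f$ and $RPF^*$ to $\sum f^*$.

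We write $\phi+i^r$ for the state with $i^r$ added to $\sigma$, and $\phi^\pm=(\sigma,\kappa\pm1)$; the same notation is used for
totals. Put $\Delta_iF(\phi)=F(\phi+i)-F(\phi)$. Conditioning on the last pool part gives
\begin{equation}\label{eq:pool}
  (\kappa+1)(WF)(\phi^+)=\tfrac12\sum_{i>L}(WF)(\phi+i),
\end{equation}
and the same holds with $F=1$. For $\kappa\ge1$, $W(\tot+i)$ is nonincreasing in $i$ and at most $W(\tot)$. For the last claim, add a
part $1$ to the core and add $i-1$ to the first pool part.

\subsection{Good states}
The \emph{box} is the set of totals with
\[
  |2N\theta^2-1|\le2\delta,\qquad|2\kappa\theta-1|\le2\delta,\qquad0.6\le b\theta/\log L\le4C_1 .
\]
Let $\theta'<\theta$ be a multiple of $\theta$ by an absolute constant close to $1$, chosen below and before $\delta$. Define
\[
  \omega_i=\frac{i\,\bigl(y(s_i)+\frac12e^{-\theta'i}\bigr)}{1-e^{-\theta'i}}+\frac\beta2,\qquad
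  T(\sigma)=\sum_{h:\,s_h\ge1}\frac{w_{s_h-1}}{w_{s_h}}\sum_{i>h}e^{-\theta'(i-h)}\omega_i .
\]
A state is \emph{good} if it satisfies the following conditions.
\begin{enumerate}[label=(G\arabic*)]
\item $|2N\theta^2-1|\le\delta$, $|2\kappa\theta-1|\le\delta$ and $0.65\le b\theta/\log L\le3.5C_1$. Every part of $\sigma$ is at most
  $\delta\beta^2/4$, and the parts of $\sigma$ that are at most $i_1$ have sum at most $\delta n$.
\item $\sigma$ has at least $0.95\beta\Lambda$ parts of size at most $\beta^{0.97}$. For some $H$ as in (R3), at least $0.95H$ sizes
  $j\in(H,2H]$ have $s_j\ge\Lambda^4$.
\item $T(\sigma)\le0.86\cdot2n\beta$.
\end{enumerate}

\begin{lemma}\label{lem:good}
A random lift of a regular partition has a good state w.o.p.
\end{lemma}

\begin{proof}
The numbers $t_i=m_i-s_i$, $i>L$, are independent, with $\Prob(t_i=t)=2^{-t}w_{m_i-t}/t!$. So w.o.p.\ they are all at most $\Lambda$,
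which gives (G2). With $w_{-1}=0$, \eqref{eq:w} yields
\[
  \E t_i=\tfrac12\one[m_i>0],\qquad \E\frac{w_{s_i-1}}{w_{s_i}}=\one[m_i>0],\qquad \E\,y(s_i)=m_i+\tfrac12 .
\]
The limit shape in (R1) has area $\zeta_2\beta^2=n$. Hence the parts outside $[u\beta,\beta/u]$ have an arbitrarily small share of
$n$, once $u$ and then $\eta$ are small. This gives the last two conditions in (G1). It also shows that
$(\E\kappa/\beta,\ \E N/\beta^2)\to(\frac12,\frac12)$ as $\eta\to0$.

Each term of $T$ involves two different sizes, so its mean factorises. If $\theta'$ were equal to $\theta$, then $\E T/\beta^3$ would
tend to
\[
  \int_0^\infty e^{-u}\int_u^\infty e^{-(v-u)}\Bigl(\frac v{(1-e^{-v})^2}-\frac v2+\frac12\Bigr)dv\,du=2\zeta_2-\frac12<0.849\cdot2\zeta_2 .
\]
By continuity we can fix $\theta'/\theta<1$ so that the limit is below $0.85\cdot2\zeta_2$. Here the sizes above any $h\ge\beta$
contribute $O(\beta n_{>h})$ to $T$ and at most $n_{>h}$ to $N$, which is small for $h$ a large multiple of $\beta$. Each of the
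$O(\beta)$ occupied sizes below $\beta\Lambda$ affects $\kappa$, $N$ and $T$ by $O(\Lambda)$, $O(\beta\Lambda^2)$ and
$O(\beta^2\Lambda^2)$ respectively, as long as $t_i\le\Lambda$. The bounded differences inequality~\cite{McD} completes the proof.
\end{proof}

Consequently the total weight of $|f|$ and $|f^*|$ on lifts with states that are not good is negligible, even after multiplication
by $n^C$.

\subsection{The weights of states}
Put $\beta_1=N/\kappa$ and $x=1-(\kappa-1)/N$. Let $\Omega$ be the set of complex triples whose coordinates are within one per cent
of those of a point of the box. On $\Omega$ we have $|e^{-b/\beta_1}|\le L^{-0.55}$.

\begin{lemma}\label{lem:W}
There is an analytic function $\tilde W$ on $\Omega$ with $W=(1+O(n^{-M}))\tilde W$ at integer points and
\[
  \partial_N\log\tilde W=\frac1{\beta_1}+O(\theta^2L^3),\qquad
  \partial_b\log\tilde W=-\frac{1-(1+O(L^{-1/2}))Le^{-b/\beta_1}}{\beta_1}+O(\theta^2L^3).
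\]
\end{lemma}

\begin{proof}
A core has sum $a\le a_0:=\beta L\Lambda$, and
\begin{equation}\label{eq:V}
  V(a)=\binom{N-1}{\kappa-1}x^a\prod_{s=1}^a\Bigl(1-\frac{(\kappa-1)s}{(N-s)(N-\kappa+1)}\Bigr).
\end{equation}
Expand the logarithm of the product in powers of $s$, sum over $s$, and exponentiate. Up to $O(n^{-M})$, the product is a polynomial
$\Pi(a)$ of bounded degree with coefficients analytic in $(N,\kappa)$. Its constant term is $1$, and its other terms have total size
$O(\theta L^3)$ at $a=a_0$. The cores have generating function
$\Phi_b(x)=x^b\prod_{i=1}^{L-1}(1-x^{b+i})/(1-x^i)$. So we may take
\[
  \tilde W=\frac{2^{-\kappa}}{\kappa!}\binom{N-1}{\kappa-1}\,\Pi(x\partial_x)\,\Phi_b(x).
\]
On a slightly larger domain, $x\partial_x\log\Phi_b=O(a_0)$. Cauchy's estimates then give
$\Pi(x\partial_x)\Phi_b=(1+O(\theta L^3))\Phi_b$, and show that the factor $1+O(\theta L^3)$ contributes $O(\theta^2L^3)$ to both
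logarithmic derivatives. Differentiate the remaining explicit factors.
\end{proof}

Adding a part $i$ to $\sigma$ lowers $N$ by $i$ and $b$ by $1$. Call a block $i^r$ \emph{short} if $ir\le\beta\Lambda^2$. Inside the
box, Lemma~\ref{lem:W} gives
\begin{equation}\label{eq:ratio}
  \frac{W(\tot+i^r)}{W(\tot)}=
  \begin{cases}\exp\bigl(-(1+O(L^{-1/2}))\,ir/\beta_1\bigr)&\text{for short blocks,}\\
  \exp\bigl(-(1+O(\delta))\,ir\theta\bigr)&\text{for all blocks.}\end{cases}
\end{equation}

\subsection{The main term}
Introduce the coordinates
\[
  u_1=\frac{|\sigma|-(\zeta_2-\frac12)\beta_1^2}n,\qquad u_2=\theta\Bigl(\kappa-\frac{\beta_1}2\Bigr),\qquad
  u_3=\frac\theta\Lambda\Bigl(\ell(\sigma)+\frac{\beta_1}2-\beta_1\log\frac{\beta_1}L\Bigr),
\]
and let $|u|$ be the maximum norm. In the box, $|u|=O(\delta)$. The relation $n=|\sigma|+(\beta_1+L)\kappa$ is a quadratic equation for
$\beta_1$. It shows that the totals are analytic functions of $u$, and that
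$\beta_1/\beta=1-\frac12u_1-\frac1{2\zeta_2}u_2+O(|u|^2+L\theta)$. Moreover
\[
  b/\beta_1=(k+1)/\beta_1-\log(\beta_1/L)-(\Lambda u_3+u_2)\beta/\beta_1 .
\]
Write $Le^{-b/\beta_1}=\gamma e^{-z}$, where $\gamma$ is the value at $u=0$. Since $k\theta\sim\Lambda$, we have $\gamma=\beta^{o(1)}$ and
\begin{equation}\label{eq:z}
  z=\Lambda\bigl(v\cdot u+O(\delta|u|)\bigr),\qquad v:=\Bigl(\frac12,\ \frac1{2\zeta_2},\ -1\Bigr).
\end{equation}
In the box, $-0.45\log L\le z\le5C_1\log L$. Put $J=(1-e^{-z})/z$. Then $c/\log L\le J\le L^{1/2}$ and $|d\log J/dz|\le1$. Adding a
part $i$ changes $z$ by $o(i\theta)$. Hence the second line of \eqref{eq:ratio} also holds for $JW$. In the same way, for
$L<h<i$ with the totals in the box,
\begin{equation}\label{eq:JW}
  (JW)(\tot+i)\le(1+o(1))\,e^{-\theta'(i-h)}(JW)(\tot+h).
\end{equation}

By Lemma~\ref{lem:W}, $R=1+\beta_1^{-1}\bigl(1-(1+O(L^{-1/2}))\gamma e^{-z}\bigr)+O(\theta^2L^3)$. We define $\gamma_0$ and $\hat R$ in
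three cases.
\begin{itemize}
\item If $\frac14\le\gamma\le4$, let $\gamma_0=\gamma$ and $\hat R=R$.
\item If $\gamma<\frac14$, let $\gamma_0=\frac12$ and $\hat R=1+\beta_1^{-1}(1-\gamma_0e^{-z})-\theta^{3/2}\le R$.
\item If $\gamma>4$, let $\gamma_0=2$ and $\hat R=1+\beta_1^{-1}(1-\gamma_0e^{-z})+\theta^{3/2}\ge R$.
\end{itemize}
We have $1+e^{-z}\le CJ(1+|z|)\le C\epsilon J\Lambda$. So in all three cases
\begin{equation}\label{eq:Rhat}
  \hat R=1+\theta(1-\gamma_0)+\theta\Lambda J\bigl(\gamma_0\,v\cdot u+O(\delta|u|+L^{-1/2})\bigr).
\end{equation}
We shall find $\rho_0=1+\theta(1-\gamma_0+o(1))$. Under the sign conditions of Theorem~\ref{thm:B} we then have $(R-\hat R)F\ge0$.
Therefore, up to a negligible error,
\begin{equation}\label{eq:split}
  \sum f^*-\rho_0\sum f\ \ge\ \sum_{\phi\text{ good}}RP\,(F^*-F)+\sum_{\phi\text{ good}}P\,(\hat R-\rho_0)F .
\end{equation}

%======================================================================
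\section{Ingredient bounds}\label{sec:ingr}
%======================================================================

Fix a state $\phi$ in the box. Let $\Q$ and $\Q^*$ be the laws of the core for lifts from $Y$ and from $X$. They are proportional to
$V(|\cc|)$. Let $g(\cc)$ and $g^*(\cc)$ be the averages of $f$ and $f^*$ over all pools, the core being $\cc$.

\subsection{Removing a part from the core}
For a core $\cc$ with $b$ parts, let
\[
  \pi_j(\cc)=\frac{x^{m_1+\dots+m_{j-1}}(1-x^{m_j})}{1-x^b}\qquad(1\le j\le L).
\]
These numbers sum to $1$. For a core $\cc'$ with $b-1$ parts, the following sum telescopes:
\begin{equation}\label{eq:remove}
  \sum_{j\le L}x^j\pi_j(\cc'+j)=\frac{x(1-x^{b+L-1})}{1-x^b}.
\end{equation}
So removing a part by the rule $\pi$ carries the law $\Q_x\propto x^{|\cc|}$ on cores with $b$ parts exactly to the corresponding law
for $b-1$ parts. By \eqref{eq:V}, $\Q$ has density $1+o(1)$ with respect to $\Q_x$. Also, if $\cc\sim\Q$ and $j\sim\pi(\cc)$, then
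$\cc-j$ has density $1+O(\theta^2L^3)$ with respect to $\Q^*$. For this random pair put
\[
  e(\cc,j)=g^*(\cc-j)-g(\cc),\qquad E(\phi)=\E|e(\cc,j)| .
\]

\begin{lemma}\label{lem:core}
We have $\E_{\Q}|g-F|+\E_{\Q^*}|g^*-F^*|\le\beta L^CE$ and $F^*-F=\E\,e+o(E)$. In particular $|F^*-F|\le2E$.
\end{lemma}

\begin{proof}
It suffices to bound the mean absolute deviation of $g$ under $\Q_x$ by $\beta L^CE$. The bound for $g^*$ then follows from the
triangle inequality, and the formula for $F^*-F$ from the density estimate above.

Reveal $m_1,m_2,\dots$ in turn. Fix $i<L$, condition on $m_1,\dots,m_{i-1}$, and let $r$ be the number of remaining parts. The law $p$
of $m_i$ on $\{0,\dots,r\}$ is log-concave, since
\[
  \frac{p(s+1)}{p(s)}=\frac{1-x^{r-s}}{x(1-x^{r-s+L-i-1})}.
\]
Thus $p(s')p(s'')\le p(s)p(s'+s''-s)$ for $s'\le s<s''$, and so
\[
  \Prob(m_i\le s)\,\Prob(m_i>s)\le p(s)\min(s+1,r-s).
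\]
Let $\bar g(s)$ be the conditional mean of $g$ given $m_i=s$. The $i$th martingale difference has conditional mean modulus at most
$2\sum_sp(s)\min(s+1,r-s)\,|\bar g(s+1)-\bar g(s)|$.

The conditional laws at $s$ and $s+1$ can be coupled by \eqref{eq:remove}, applied to the sizes above $i$. The coupling replaces a part
$j>i$ by $i$, with a probability $\pi'_j\le L^Cm_j/(r-s)$; here we use $x^b\ge L^{-C}$. The resulting change in $g$ is at most
$|e(\cc,j)|+|e(\cc-j+i,i)|$. Use the factor $r-s$ for the first of these terms and $s+1$ for the second. Since
$\Q_x(\cc)\asymp\Q_x(\cc-j+i)$, the martingale difference has mean modulus at most $L^C\,\E\sum_jm_j|e(\cc,j)|$. Finally
$m_j\le\beta L^C\pi_j$. Sum over $i$.
\end{proof}

\subsection{Adding a part to the pool}
Fix a core $\cc'$ with $b-1$ parts, and let $j\le i_1$. Let $g^{(j)}(\cc')$ be the average of $f$ over the partitions formed by
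$\cc'$, $\sigma$, one extra part $j$, and a pool. This is $g(\cc'+j)$ if $j\le L$, and it is the function $g$ of the state $\phi+j$
if $j>L$. Put $\phi_p=\phi^-+(L+p)$, and let $g_p^*$ be the function $g^*$ of that state.

\begin{lemma}\label{lem:deposit}
We have
\[
  g^*-g^{(j)}=\partial_j+\sum_{p\le j}\eta_p\,(g_p^*-g^*).
\]
Here $\partial_j\ge0$ is an average of $f^*(\mu)-f(\lambda)$ over the edges that merge $j$ with a pool part. The pool is uniform, and
each of its parts is chosen with probability at least $n^{-2}$. The coefficients satisfy $\eta_p=O(p\theta^2)$ and vary with $\cc'$
by a factor $1+O(\theta L^2)$.
\end{lemma}

\begin{proof}
After the merge, the pool is a composition $(p_1,\dots,p_\kappa)$ of $N'=N-|\cc'|$. Choose it uniformly, and mark the index $s$ with
probability $p_s/N'$. The probability that the marked entry equals $p$ is
\[
  \eta'_p=\frac{\kappa p}{N'}\binom{N'-p-1}{\kappa-2}\Big/\binom{N'-1}{\kappa-1}=O(p\theta^2),
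\]
and on this event $f^*$ has mean $g_p^*$. If the marked entry exceeds $j$, subtract $j$ from it. This gives a composition
$(q_1,\dots,q_\kappa)$ of $N'-j$, marked at $s$ with weight $q_s+j$. It is uniformly distributed, because $\sum_s(q_s+j)$ is constant.
So $g^*=(1-\sum\eta'_p)(g^{(j)}+\partial_j)+\sum\eta'_pg_p^*$, with sums over $p\le j$. Now $\sum\eta'_p=O(1/\Lambda)$, and we take
$\eta_p=\eta'_p/(1-\sum\eta'_p)$. The dependence on $\cc'$ is read off from the formula.
\end{proof}

Put $Z_j(\phi)=\theta^2\sum_{p\le j}p\,|F(\phi_p)-F(\phi)|$. For a core removal, Lemmas~\ref{lem:core} and~\ref{lem:deposit} give
\begin{equation}\label{eq:coredep}
  \E|e-\partial_j|\le CZ_L(\phi)+\theta L^C\sum_{p\le L}\bigl(E(\phi)+E(\phi_p)\bigr).
\end{equation}
For $L<j\le i_1$, we instead average Lemma~\ref{lem:deposit} over $\Q^*$ before taking absolute values. By \eqref{eq:V}, $\Q^*$ has
density $1+O(j\theta^2L^2)$ with respect to the law $\Q$ of $\phi+j$. It has density $1+O(\theta L^2)$ with respect to the law
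$\Q^*$ of $\phi_p$. Lemma~\ref{lem:core} bounds the effect of these changes of measure, and gives
\begin{equation}\label{eq:dep}
\begin{aligned}
  |\Delta_jF(\phi)+\E_{\Q^*}\partial_j|\le{}&CZ_j(\phi)+2E(\phi)+j\theta L^CE(\phi+j)\\
  &+\theta^2L^C\sum_{p\le j}p\bigl(E(\phi)+E(\phi_p)\bigr).
\end{aligned}
\end{equation}
So, up to these errors, adding a small part to $\sigma$ can only decrease $F$.

%======================================================================
\section{Proof of Theorem B}\label{sec:B}
%======================================================================

Negligible terms are omitted from the inequalities in this section. When we sum inequalities with weights, the total coefficient
of a given term is called its \emph{load}.

\subsection{An exact identity}
Let $\chi=(\chi_1,\chi_2,\chi_3)$ be a function of the totals that vanishes outside the box, with $|\chi|\le n$. Put
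$\chi_{[i]}=\frac in\chi_1+\frac\theta\Lambda\chi_3$, and define $\cA\chi$ by
\[
\begin{aligned}
  \frac{\cA\chi}{\theta\Lambda}={}&\frac{|\sigma|}n\chi_1+\theta\kappa\chi_2+\frac\theta\Lambda\ell(\sigma)\chi_3\\
  &-\sum_{i>L,\ r\ge1}e_r\frac{(W\chi_{[i]})(\tot+i^r)}{W(\tot)}-\frac\theta2\chi_2(\tot^+)\sum_{i>L}\frac{W(\tot+i)}{W(\tot)} .
\end{aligned}
\]

\begin{lemma}\label{lem:stein}
We have $\sum_\phi PF\,\cA\chi=\sum_{\phi,\,i>L}a_\chi(\phi,i)\,\Delta_iF(\phi)$, where
\[
  a_\chi(\phi,i)=\theta\Lambda\,w(\sigma)\Bigl\{\sum_{q\ge1}\bigl(y(s_i)+\tfrac12\one[q\ge2]\bigr)(W\chi_{[i]})(\tot+i^q)
  +\frac\theta2\chi_2(\tot^+)W(\tot+i)\Bigr\}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:w}, $\sum_\phi PF\,s_i\chi_{[i]}=\sum_{\phi,r}e_rw(\sigma)(W\chi_{[i]}F)(\phi+i^r)$. So the terms with $\chi_1$ and $\chi_3$
form a weighted sum of the differences $F(\phi+i^r)-F(\phi)$. Split each of these into $r$ single steps. Consider a step that starts
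at multiplicity $s$ and lies $q$ steps from the end of its block. It collects the factor $\sum_{u\le s}w_{s-u}e_{u+q}$, which by
\eqref{eq:w} equals $w_s(y(s)+\frac12\one[q\ge2])$. The terms with $\chi_2$ follow from \eqref{eq:pool}.
\end{proof}

Let $\cS$ be the set of \emph{steps} $(\phi,i)$ such that $\phi$ and $\phi+i$ lie in the box and at least one of them is good. Since
$|a_\chi(\phi,i)|\le n^C\min(P(\phi),P(\phi+i))$, the steps with no good end contribute negligibly. By (G1), a step outside $\cS$ with
a good end has $\phi$ good and $i\ge c\delta\beta^2$. Then $P(\phi+i)/P(\phi)$ is exponentially small, and the step is again
negligible. So Lemma~\ref{lem:stein} holds with the sums restricted to good states and to $\cS$. The same remark applies to the loads
below: only steps in $\cS$, and terms $E(\phi)$ with $\phi$ good, need to be estimated.

Short blocks change $u$ and $z$ by $O(\Lambda^2/L)$. The other blocks contribute $n^{-\omega(1)}$ to $\cA\chi$ at a good state.
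Suppose that $|\chi|\le K$ at $\tot$, at $\tot^+$ and after adding any short block, and that $\chi$ varies by $O(KL^{-1/3})$ among
these points. Evaluating the sums in $\cA\chi$ by \eqref{eq:ratio} gives, at a good state,
\begin{equation}\label{eq:Alocal}
  \cA\chi=\theta\Lambda\bigl(u\cdot\chi+O(KL^{-1/3})\bigr)+n^{-\omega(1)} .
\end{equation}
This is the reason for the choice of $u$.

In view of \eqref{eq:Rhat}, take $\chi^0=Jv$ on the box. Write $a_{\chi^0}=a^+-a^-$, where $a^+\ge0$ comes from the first two
coordinates and $a^-\ge0$ from the third. Put
\[
  \cD^\pm=\sum_{\cS}a^\pm|\Delta_iF|,\qquad\cD=\cD^++\cD^-,\qquad\cE=\sum_{\phi\text{ good}}PE .
\]
Summing the series in $q$ by \eqref{eq:ratio}, we find for steps in $\cS$ that
\begin{align}
  a^+&\asymp\theta^2\Lambda(s_i+1)(1+i\theta)(JP)(\phi+i),\qquad a^-\asymp\theta^2(s_i+1)(1+\beta/i)(JP)(\phi+i),\label{eq:a}\\
  a^+&\le(1+o(1))\frac{\theta\Lambda}{2n}\,\omega_i\,w(\sigma)(JW)(\tot+i),\label{eq:aplus}\\
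  a^-&\ge(1-O(\delta))\frac{\theta s_i}i(JP)(\phi)\qquad(i\le\beta^{0.97}).\label{eq:aminus}
\end{align}
In the $\chi_2$ term we have replaced $J(\tot^+)$ by $J(\tot+i)$. Their ratio is $1+o(1)$ for $i\le\beta^{3/2}$. For larger $i$ it is
at most $L$, and the term is $o(1)$ times the $\chi_1$ term. By \eqref{eq:a}, $a^+/a^-\asymp i\theta\Lambda$.

\subsection{Small parts}
\begin{lemma}\label{lem:small}
We have
\begin{gather}
  \sum_{\phi\text{ good}}RP(F^*-F)\ge\tfrac12\cE-o(\cD),\label{eq:s1}\\
  \sum_{(\phi,j)\in\cS,\ j\le i_1}a^-(\Delta_jF)_+\le O(\sqrt\delta)\,\cD+o(\cE),\label{eq:s2}\\
  \partial(f)\le n^C(\cD+\cE).\label{eq:s3}
\end{gather}
\end{lemma}

\begin{proof}
We sum \eqref{eq:coredep} with weights $P(\phi)$, and \eqref{eq:dep} with weights $a^-(\phi,j)\asymp\theta(s_j+1)JP/j$. All states in
one of these inequalities have comparable $P$ and $J$. The term $2E(\phi)$ in \eqref{eq:dep} has load
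$O(\theta J(k/L+\Lambda))P=o(P)$. The other $E$ terms have load $O(\theta L^C)P$, because $\sum s_j=O(\beta\Lambda)$ and
$\sum_{j\le i_1}j(s_j+1)=O(n)$. Together they contribute $o(\cE)$.

For the $Z$ terms use $|F(\phi_p)-F(\phi)|\le|\Delta_{L+p}F(\phi^-)|+|F(\phi)-F(\phi^-)|$. By \eqref{eq:pool} and the $\chi_2$ term of
$a^+$,
\[
  P(\phi)\,|F(\phi)-F(\phi^-)|\le\frac{C\beta}{\Lambda J}\sum_ia^+(\phi^-,i)\,|\Delta_iF(\phi^-)| .
\]
The load on $|F(\phi)-F(\phi^-)|$ is $O(\theta^2L^2P)$ from \eqref{eq:coredep} and $O(\theta JP)$ from \eqref{eq:dep}. So these terms
contribute $o(\cD)$.

The step $(\phi^-,L+p)$ has $a^++a^-\ge c\,\theta^2JP\,(\Lambda+\beta/(L+p))$. Its load from \eqref{eq:coredep} is $O(\theta^2LP)$ for
$p\le L$, which is $o(a^-)$. By (G1), its load from \eqref{eq:dep} is at most
\[
  C\theta^3JP\sum_{p\le j\le i_1}\frac{p(s_j+1)}j\le C\theta^2JP\bigl(1+\min(\Lambda,\delta\beta/p)\bigr).
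\]
This is $O(\sqrt\delta)(a^++a^-)$. For $p\le L$ we use $\Lambda=o(\beta/L)$, and otherwise
$\min(\Lambda,\delta\beta/p)\le\sqrt\delta\,(\Lambda+\beta/p)$. We have shown that
\[
  \sum P\,\E|e-\partial_j|=o(\cD+\cE),\qquad \sum a^-\,|\Delta_jF+\E_{\Q^*}\partial_j|\le O(\sqrt\delta)\cD+o(\cE).
\]
Since $\partial_j\ge0$, we have $\E e\ge E-2\E|e-\partial_j|$. Now \eqref{eq:s1} follows from Lemma~\ref{lem:core}, and \eqref{eq:s2} is
immediate. Also, the weighted sums of the $\partial_j$ are $O(\cD+\cE)$.

Finally, consider a light edge at a regular $\lambda$, merging $j$ with $h$. With probability at least $1/9$, a random lift of
$\lambda$ is good, has a copy of $h$ in the pool, and has a copy of $j$ outside the pool. So the edge appears in those weighted sums
with coefficient at least $n^{-C}$. This proves \eqref{eq:s3}.
\end{proof}

\subsection{Large parts}
The next lemma supplies the margin on which the proof rests. Put $i_0=7\beta^{0.99}$.

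\begin{lemma}\label{lem:large}
We have $\displaystyle\sum_{(\phi,i)\in\cS,\ i\ge i_0}a^+(-\Delta_iF)_+\le0.95\,\cD^-+o(\cE)$.
\end{lemma}

\begin{proof}
For $h,j>L$, the lifts from $Y$ with state $\phi+h+j$ and the lifts from $X$ with state $\phi+(h+j)$ have the same cores and pools.
Corresponding partitions are joined by an edge. So
\[
  F(\phi+h+j)\le F^*(\phi+(h+j))\le F(\phi+(h+j))+2E(\phi+(h+j)).
\]
Suppose $i=j_1+\dots+j_r$, with all $j_t>L$ and with partial sums $h_t$. Reading $\phi+h_0$ as $\phi$, we get by telescoping
\begin{equation}\label{eq:path}
  -\Delta_iF(\phi)\le\sum_t|\Delta_{j_t}F(\phi+h_{t-1})|+2\sum_tE(\phi+h_t).
\end{equation}

\emph{The decomposition.} Let $(\phi,i)\in\cS$ with $i\ge i_0$. By (G2), $\sigma$ has at least $0.94\beta\Lambda$ parts of size at most
$\beta^{0.97}$. Also there is a power of two $H$ such that at least $0.94H$ sizes $j'\in(H,2H]$ are \emph{rich}, meaning
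$s_{j'}\ge\Lambda^3$. Every integer in $[2.8H,3.2H]$ is an ordered sum of two rich sizes in at least $H/2$ ways.

Choose a uniformly random part $j\le\beta^{0.97}$ of $\sigma$, and choose $U$ uniformly in $\{0,\dots,j-1\}$. Begin with a uniformly
random pair of rich sizes with sum $3H+U$. Append copies of $j$ for as long as the current sum is at most $i-3H$. End with a
uniformly random pair of rich sizes that brings the sum to $i$. All states on this path lie in the box. We average \eqref{eq:path}
over the choices, multiply by $a^+(\phi,i)$, and sum.

\emph{Copies of $j$.} Fix $(\phi',j)\in\cS$ with $j\le\beta^{0.97}$, where $\phi'=(\sigma',\kappa)$ has multiplicities $s'$. This step
is used only by paths with $\phi=\phi'-h$ for some part $h$ of $\sigma'$, and with $i>h$. Because $U$ is uniform, each such path uses it
with probability at most $s'_j/(0.94\beta\Lambda j)$. By \eqref{eq:aplus} and \eqref{eq:JW},
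\begin{equation}\label{eq:through}
  \sum_h\sum_{i>h}a^+(\phi'-h,i)\le(1+o(1))\frac{\theta\Lambda}{2n}\,T(\sigma')\,(JP)(\phi').
\end{equation}
One of $\phi'$ and $\phi'+j$ is good, and one small part changes $T$ by $O(\beta^2\Lambda)$. So $T(\sigma')\le0.87\cdot2n\beta$. The load
is therefore at most $(\frac{0.87}{0.94}+o(1))\,\theta s'_j(JP)(\phi')/j$. By \eqref{eq:aminus}, this is at most $0.95\,a^-(\phi',j)$.

\emph{Rich sizes.} Fix $(\phi',j')\in\cS$ with $j'$ rich. It determines $H$, and $a^-(\phi',j')\ge c\,\theta\Lambda^3JP/H$. The size $j'$
is the first summand with probability at most $2/H$. It is the second summand, with preceding sum $h$, with probability at most
$p(h)/H$. It is one of the last two summands, with preceding sum $h$, with probability at most $\tilde p(i-h)/H$. Here $p$ and
$\tilde p$ depend only on $(\phi',j')$, are supported in $[1,3H]$, and have sum $O(1)$. Indeed, each pair of rich sizes has conditional
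probability at most $2/H$, and given $j$ the sum of each pair is uniform on an interval of length $j$. Now
\[
  a^+(\phi'-h,i)\le C\theta^2\Lambda(s'_i+1)(1+i\theta)e^{-\theta'(i-h)}(JP)(\phi'),\qquad\sum_is'_i(1+i\theta)=O(\beta\Lambda),
\]
and $h$ is zero or a part of $\sigma'$. So the load is $O(\theta\Lambda^2JP/H)=o(a^-)$.

\emph{The terms $E$.} A given $h<i$ is a partial sum with probability $O(1/L)$. By \eqref{eq:through}, these occurrences put a load
$O(J\Lambda/L)P$ on $E$ at a good state. The final sums $h_r=i$ add $O(\theta\Lambda^2J)P$, by \eqref{eq:a}. Both are $o(P)$.
\end{proof}

\begin{corollary}\label{cor:main}
We have $\sum_{\phi\text{ good}}PF\,\cA\chi^0\ge0.01\,\cD-o(\cE)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:stein}, the sum equals $\cD-2\sum a^+(-\Delta_iF)_+-2\sum a^-(\Delta_iF)_+$. We have $a^+=o(a^-)$ for $i<i_0$ and
$a^-=o(a^+)$ for $i>i_1$. So the last sum is $O(\sqrt\delta)\cD+o(\cE)$, by \eqref{eq:s2}. The other sum is at most $\cD^+$, and by
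Lemma~\ref{lem:large} it is also at most $0.96\,\cD^-+o(\cE)$. Twice that sum is therefore at most
$0.98\,\cD^++1.02\cdot0.96\,\cD^-+o(\cE)\le0.98\,\cD+o(\cE)$.
\end{proof}

\subsection{Removing the error in the main term}
If $|\chi|\le KJ$, then $|a_\chi|\le CK(a^++a^-)$. So Lemma~\ref{lem:stein} gives
\begin{equation}\label{eq:dom}
  \Bigl|\sum_{\phi\text{ good}}PF\,\cA\chi\Bigr|\le CK\cD .
\end{equation}

\begin{lemma}\label{lem:trace}
We have $\displaystyle\sum_{\phi\text{ good},\ |u|\ge\Lambda^{-2}}\theta\Lambda J\,|u|\,P\,|F|\le C\cD$.
\end{lemma}

\begin{proof}
Let $S(t)=\min\bigl(1,\exp(\Lambda^4(t-\Lambda^{-2}))\bigr)$. For a coordinate $l$ and a sign, let $\chi_l=\pm JS(\pm u_l)$, the other two
coordinates of $\chi$ being zero. A short block changes $\chi$ by a factor $1+O(\Lambda^6/L)$. By \eqref{eq:Alocal},
$\cA\chi\ge\frac12\theta\Lambda J|u_l|$ where $\pm u_l\ge\Lambda^{-2}$. Elsewhere $\cA\chi\ge-n^{-\omega(1)}$, because
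$S\le e^{-\Lambda^2/2}$ where $\pm u_l\le\frac12\Lambda^{-2}$. Since $F$ has constant sign, \eqref{eq:dom} gives the claim on summing over
the six choices.
\end{proof}

\begin{lemma}\label{lem:correct}
There are $\rho_0=1+\theta(1-\gamma_0+o(1))$ and $\chi'$ with $|\chi'|\le C\delta J$, both independent of $f$, such that at good states
\[
  \hat R-\rho_0-\gamma_0\cA\chi^0-\cA\chi'=
  \begin{cases}O(n^{C-M})&\text{if }|u|<\Lambda^{-2},\\O(\delta\,\theta\Lambda J|u|)&\text{if }|u|\ge\Lambda^{-2}.\end{cases}
\]
\end{lemma}

\begin{proof}
We work on complex polydiscs $|u|\le\varrho/\Lambda$ with $\frac14\le\varrho\le2$. They lie in $\Omega$, and $z=O(1)$ on them. Replace $W$ by
$\tilde W$ in $\hat R$ and in $\cA$, and keep only the short blocks. At integer points this changes the values by $O(n^{C-M})$, and
it makes $\hat R$ and $\cA\chi$ analytic whenever $\chi$ is. The first line of \eqref{eq:ratio} holds for $\tilde W$ on these polydiscs.
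So \eqref{eq:Alocal} holds there too, by Cauchy's estimates, after a fixed decrease of $\varrho$; here $K$ is the supremum of $|\chi|$.

By \eqref{eq:Rhat}, for $\varrho=1$,
\[
  \hat R-1-\theta(1-\gamma_0)-\gamma_0\cA\chi^0=\theta\Lambda\,h_0,\qquad h_0=O(\delta|u|+L^{-1/3}).
\]
Given an analytic function $h_q$, write $h_q=h_q(0)+u\cdot\chi^{(q)}$ with $\chi^{(q)}=\int_0^1\nabla h_q(tu)\,dt$. Define
$h_{q+1}=u\cdot\chi^{(q)}-\cA\chi^{(q)}/(\theta\Lambda)$. For $\varrho=\frac12$ we have $|\chi^{(0)}|\le C\delta$. At each later stage we
decrease $\varrho$ by a small fixed amount. Cauchy's estimates then lose a factor at most $\Lambda^2$, while \eqref{eq:Alocal} gains
$O(L^{-1/3})$. After a number of stages depending only on $M$ and $\epsilon$, we reach $|h_q|\le n^{-M}$ with $\varrho\ge\frac14$.

Let $\rho_0=1+\theta(1-\gamma_0)+\theta\Lambda\sum_qh_q(0)$; the last term is $O(\theta\Lambda L^{-1/3})$. Let $\chi'$ be
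$\sum_q\chi^{(q)}$ multiplied by a cutoff. The cutoff is $1$ for $|u|\le2\Lambda^{-2}$, is $0$ for $|u|\ge3\Lambda^{-2}$, and is linear in
$|u|$ between. The first case of the lemma holds by construction. The second follows from \eqref{eq:Rhat} and \eqref{eq:Alocal},
because $L^{-1/3}=o(\Lambda^{-2})$.
\end{proof}

\subsection{Conclusion}
Insert Lemma~\ref{lem:correct} into \eqref{eq:split}. By \eqref{eq:dom} and Lemma~\ref{lem:trace}, the correction $\chi'$ and the
remainder cost $O(\delta)\cD$. Since $\gamma_0\ge\frac14$, \eqref{eq:s1} and Corollary~\ref{cor:main} give
\[
  \sum f^*-\rho_0\sum f\ \ge\ \tfrac13\cE+c\,\cD .
\]
By \eqref{eq:s3}, the right side is at least $n^{-C}\partial(f)$. A good state with $b\ge1.5\beta\log L$ has $z\ge0.4\log L$. There
$|u|\ge\Lambda^{-2}$ and $\Lambda J|u|\ge cJz\ge c/2$, by \eqref{eq:z}. So Lemmas~\ref{lem:trace} and~\ref{lem:good} show that $\cD$ also
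dominates the second term in Theorem~\ref{thm:B}. \qed

%======================================================================
\section{Proof of the Main Theorem}\label{sec:assembly}
%======================================================================

\subsection{Expansion within a level}
We use the following theorem of Morris and Sinclair~\cite{MS}. Given $D$ positive weights and a capacity, consider the $0$--$1$
vectors of total weight at most the capacity. The lazy random walk on these vectors that changes one coordinate at a time has mixing
time bounded by a fixed polynomial in $D$, independent of the weights and the capacity. By the usual conductance bound, a set $S$
containing at most half of the vectors is left by at least $cD^{-C}|S|$ edges.

\begin{lemma}\label{lem:cheeger}
Let $S\subset Y$ with $|S|\le|Y|/2$. There are at least $n^{-C}|S|$ pairs $\lambda\in S$, $\lambda'\in Y\setminus S$ that differ by moving
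one unit between the largest part and another part. If $\lambda$ is regular, such a pair is joined by a path of at most four light
edges.
\end{lemma}

\begin{proof}
Encode $\lambda\in Y$ by the gaps $c_i=\lambda_i-\lambda_{i+1}$ for $2\le i\le k+1$, where $\lambda_{k+2}=1$. The only constraint is
$\sum ic_i\le n-k-1$. Writing each $c_i$ in binary gives a knapsack with $O(n)$ items, of weights $i2^t$. Switching on the item
$(i,t)$ can be done by moving units from the first part to parts $2,\dots,i$ in cyclic order. Each unit move lies on at most $n^C$ of
these paths, because the item and the position along the path determine the starting point. This proves the first claim.

For the second, let the pair differ by $\{a,h\}\to\{a+1,h-1\}$. The largest part exceeds $n/(k+2)>L+2$. If the smaller of the two
parts is at most $i_1$ both before and after the move, use the two edges to their sum. Otherwise both parts exceed $L+1$. By (R2),
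$\lambda$ has a further part $j$ with $2\le j\le\beta^{0.97}$. Pass from $\{a,j\}$ to $\{a+1,j-1\}$ through their sum, and then from
$\{h,j-1\}$ to $\{h-1,j\}$.
\end{proof}

\subsection{The contradiction}
Take $M$ large, and let $\rho_0$ be given by Theorem~\ref{thm:B}.

\emph{The set $B$.} The functions $f_B=-\one_{\Gamma(B)}$ and $f_B^*=-\one_B$ form a monotone pair. By Theorem~\ref{thm:A},
$\|f_B\|_{\rm irr}=n^{-\omega(1)}|B|$. Since $|\Gamma(B)|<|B|$, Theorem~\ref{thm:B} gives
\begin{equation}\label{eq:finB}
  (1-\rho_0)|B|+n^{-C}\partial(f_B)\le3n^{-M}|B|\qquad\text{if }\rho_0\le1+\theta/4 .
\end{equation}

\emph{The set $A$.} Let $\psi(b)$ equal $1$ for $b\le2C_1\beta\log L$ and $0$ for $b\ge2.5C_1\beta\log L$, and let it be linear between.
Put $f_A=\psi\one_A$ and $f_1=(1-\psi)\one_A$. Define $f_A^*(\mu)$ and $f_1^*(\mu)$ as the maxima of these functions over the neighbours of
$\mu$. Let $A'=A\cap\{b\ge1.5\beta\log L\}$.

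Corollary~\ref{cor:many}, applied to the sets $\{f_1>t\}$, gives $\sum f_1^*\ge(1+c_0\theta)\sum f_1$. The function $\psi$ is
$o(\theta)$-Lipschitz, so $f_A^*+f_1^*\le1+o(\theta)$. This sum exceeds $1$ only at vertices with $b\ge2C_1\beta\log L-2$. The random
edge of $A$ shows that $\Gamma(A)$ has at most $|A'|$ such vertices. Hence
\[
  |A|>|\Gamma(A)|\ge\sum f_A^*+(1+c_0\theta)\sum f_1-o(\theta)|A'| .
\]
By Theorem~\ref{thm:A}, $\|f_A\|_{\rm irr}=n^{-\omega(1)}|A|$. As $f_A+f_1=1$ on $A$, Theorem~\ref{thm:B} now gives
\begin{equation}\label{eq:finA}
  (\rho_0-1)\sum f_A+c\,\theta|A'|+n^{-C}\partial(f_A)\le3n^{-M}|A|\qquad\text{if }\rho_0\ge1-\theta/4 .
\end{equation}

If $\rho_0\le1$, then \eqref{eq:finB} shows that $1-\rho_0\le3n^{-M}$. If $\rho_0\ge1$, then \eqref{eq:finA} shows first that
$|A'|\le|A|/2$, and then that $\rho_0-1\le6n^{-M}$. In either case both inequalities apply. Since $|B|\le n^2|\Gamma(B)|$, we obtain
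\begin{equation}\label{eq:final}
  |A'|+\partial(f_A)\le n^{C-M}|A|,\qquad\partial(f_B)\le n^{C-M}|\Gamma(B)| .
\end{equation}

The sets $A$ and $\Gamma(B)$ are disjoint, so one of them, say $S$, has at most $|Y|/2$ elements. Let $f$ be the corresponding function
$f_A$ or $f_B$, and apply Lemma~\ref{lem:cheeger} to $S$. By Theorem~\ref{thm:A} and \eqref{eq:final}, at least half of the pairs
$(\lambda,\lambda')$ have $|f(\lambda)|=1$ and only regular partitions within distance $4$ of $\lambda$. For such a pair
$f(\lambda')=0$, so the light edges joining $\lambda$ to $\lambda'$ contribute at least $1$ to $\partial(f)$. All degrees are at most
$n^2$, so each edge lies on at most $n^C$ of these paths. Thus $\partial(f)\ge n^{-C}|S|$. For large $M$ this contradicts
\eqref{eq:final}. The matchings therefore exist for all large $n$.

\subsection{Chains}
By \cite{Sz} or~\cite{Padhi}, the sequence $p(n,k)$ is unimodal; let $k_0$ be a mode. Match $P(n,k)$ into $P(n,k+1)$ for $k<k_0$, and
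$P(n,k+1)$ into $P(n,k)$ for $k\ge k_0$. The union of these matchings partitions $\Pin$ into saturated chains, each of which meets
$P(n,k_0)$. An antichain meets each chain at most once, so it has at most $p(n,k_0)$ elements. \qed

\subsection*{Results used without proof}
No computer calculation is used. Besides standard analysis, the proof quotes the theorems of Hall and K\H{o}nig, the bounded
differences inequality, and the theorem of Morris and Sinclair with the conductance bound. Unimodality of $p(n,k)$ enters only in
the last paragraph.

\end{document}
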